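\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\im}{\operatorname{Im}}
\newcommand{\dimH}{\operatorname{dim}_{\mathcal H}}

\title{Hausdorff dimension and H\"older regularity for the critical almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical almost Mathieu operator is the model behind Hofstadter's butterfly. For irrational frequencies, its spectrum is a Cantor set of Hausdorff dimension at most $1/2$. We prove that this dimension is positive whenever the continued fraction denominators of the frequency grow at most exponentially. This includes almost every frequency, as well as the golden mean. For frequencies of bounded type, we also prove that the integrated density of states is H\"older continuous, and that so is the Lyapunov exponent of analytic $SL(2,\mathbb C)$ cocycles, with no positivity assumption.
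\end{abstract}

\maketitle

\section{Introduction}\label{S_Intro}

The critical almost Mathieu operator
\begin{equation}\label{AMO}
(H_x\psi)(j)=\psi(j+1)+\psi(j-1)+v(x+j\alpha)\,\psi(j),\qquad v(x)=2\cos 2\pi x,
\end{equation}
acts on $\ell^2(\mathbb Z)$ and describes an electron in a square lattice with magnetic flux $\alpha$ per cell. It goes back to Harper \cite{Harper}, and its spectra, drawn against $\alpha$, form Hofstadter's butterfly \cite{Hofstadter}. For irrational $\alpha$, the spectrum $\Sigma_\alpha\subset[-4,4]$ does not depend on $x$ and is a Cantor set of zero measure \cite{AvilaKrikorian,Last}. Early numerical work suggested that its dimension is $1/2$, a value later questioned by Wilkinson and Austin \cite{WilkinsonAustin}. Bellissard conjectured that $\dimH\Sigma_\alpha$ equals a constant in $(0,1/2]$ for almost every $\alpha$ (see \cite{HLQZ,LastShamis}).

Jitomirskaya and Krasovsky \cite{JK} proved that $\dimH\Sigma_\alpha\le 1/2$ for every irrational $\alpha$, and the dimension vanishes if $\alpha$ is very well approximated by rationals \cite{ALSZ,LastShamis}. Much less is known from below. The closest result is due to Helffer, Liu, Qu and Zhou \cite{HLQZ}, who obtained positive dimension for a dense set of frequencies. They rely on the semiclassical analysis of Helffer and Sj\"ostrand \cite{HelfferSjostrand}, which requires all partial quotients from some point on to be large. Such frequencies form a null set that does not contain the golden mean. To our knowledge, positivity has remained open both for typical $\alpha$ and for the golden mean.

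Our strategy has a parallel in Eceizabarrena's study of Riemann's non-differentiable function \cite{Eceizabarrena}. There, an estimate at $p/q$ that is uniform in the fraction is carried over to irrational points, because its range of validity matches the error $q^{-2}$ of the continued fraction approximations. This yields a cover, and hence an upper bound for a Hausdorff dimension. We carry over an estimate for a measure instead, which yields a lower bound. A similar matching of scales is used in the phase variable: $q$ steps move $x$ by less than $1/q$, and $1/q$ is the scale on which a product of $q$ transfer matrices varies.

In this note, we show that $\dimH\Sigma_\alpha$ is bounded below by a positive absolute constant for almost every $\alpha$, and that it is positive for every $\alpha$ of bounded type. This settles the positivity in Bellissard's conjecture. We do not compute the dimension, nor do we show that it is almost surely constant. The proof occupies Sections~\ref{S_Dimension} and \ref{S_Growth}. In Section~\ref{S_Holder}, which is independent of them, we treat H\"older regularity for arbitrary analytic potentials.

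Let us fix some notation. Throughout, $\alpha=[0;a_1,a_2,\dots]$ is irrational, with convergents $p_k/q_k$ and $q_0=1$. Then
\begin{equation}\label{CF}
|q_k\alpha-p_k|<1/q_{k+1},\qquad q_{k+2}\ge 2q_k .
\end{equation}
In particular, any $q_k$ consecutive points of an orbit $x+j\alpha$ come within $2/q_k$ of every point of $\mathbb R/\mathbb Z$. The quantity
\[ \Lambda(\alpha)=\limsup_{k\to\infty}\frac{\log q_k}{k} \]
is finite if the $a_k$ are bounded, and by L\'evy's theorem it equals $\pi^2/(12\log 2)$ for almost every $\alpha$. The transfer matrices at energy $E$ are
\begin{equation}\label{Transfer}
A_m(x)=A(x+(m-1)\alpha)\cdots A(x),\qquad A(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\end{equation}
We write $\mathbb N=\{1,2,\dots\}$. The letters $C,c$ denote positive absolute constants, and any dependence is shown by a subscript.

\section{Hausdorff dimension}\label{S_Dimension}

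Since $\Sigma_\alpha$ may have dimension zero, a lower bound requires an arithmetic condition. Our main result is the following.

\begin{thm}\label{TheoremDimension}
Let $\Lambda(\alpha)<\infty$. There exists $d>0$, depending only on $\Lambda(\alpha)$, such that
\[ d\le \dimH\Sigma_\alpha\le \frac12 . \]
\end{thm}

The upper bound is that of \cite{JK}. For the lower bound we exhibit a H\"older continuous measure on $\Sigma_\alpha$, by means of the chiral gauge used in \cite{JK,WiegmannZabrodin}. Let $\mathcal A_\alpha$ be the universal $C^*$-algebra generated by two unitaries with $UV=e^{2\pi i\alpha}VU$, and let $h=U+U^*+V+V^*$. This algebra is simple, so $h$ has the same spectrum in every representation. The representation
\begin{equation}\label{Landau}
(U\psi)(j)=\psi(j+1),\qquad (V\psi)(j)=e^{2\pi i(x+j\alpha)}\psi(j)
\end{equation}
sends $h$ to $H_x$, while
\begin{equation}\label{Chiral}
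(U\psi)(j)=ie^{-\pi i j\alpha}\psi(j+1),\qquad (V\psi)(j)=-ie^{\pi i j\alpha}\psi(j+1)
\end{equation}
sends it to the Jacobi matrix
\[ (J_\alpha\psi)(j)=b_j\psi(j+1)+b_{j-1}\psi(j-1),\qquad b_j=2\sin\pi j\alpha . \]
As $b_0=0$, we may restrict $J_\alpha$ to $\ell^2(\mathbb N)$. The spectral measure $\mu$ of $\delta_1$ is then a probability measure supported on $\Sigma_\alpha$.

We estimate $\mu$ with two results. The first concerns the matrix $J_{p/q}$, defined by the same formula. It rests on Chambers' formula \cite{Chambers} and on the weights that appear in the sum rule of Last and Wilkinson \cite{LastWilkinson}.

\begin{lem}\label{LemmaRational}
Let $p/q$ be irreducible with $q\ge3$, let $\im z>0$ and let $\widetilde\psi=(J_{p/q}-z)^{-1}\delta_1$. Then $\delta_1$ and $\delta_q$ have the same spectral measure for $J_{p/q}$, and
\[ (\im z)\,\|\widetilde\psi\|^2\le 2\pi q+4|\widetilde\psi(q)| . \]
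\end{lem}

This is informative when $\im z\ll 1/q$. On the other hand, the general Combes--Thomas estimate confines the resolvent to about $1/\im z$ sites, which allows us to replace $p/q$ by $\alpha$ only when $\im z\gg 1/q$. The second result improves that estimate by a power, so that the two ranges overlap. It is proved in Section~\ref{S_Growth}.

\begin{prop}\label{PropositionDecay}
Let $\Lambda(\alpha)<\infty$. There exists $\kappa\in(0,1]$, depending only on $\Lambda(\alpha)$, such that for $z=E+i\eta$ with $|E|\le4$ and $0<\eta<1$, the vector $\psi=(J_\alpha-z)^{-1}\delta_1$ satisfies
\[ |\psi(j)|\le C_\alpha\,\eta^{-2}\exp\big(-c_\alpha\,\eta^{1/(1+\kappa)}j\big),\qquad j\in\mathbb N. \]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{TheoremDimension}]
Let $p/q$ be a convergent with $q$ large. Put $t=\kappa/6$, $\eta=q^{-1-t}$ and $z=E+i\eta$ with $|E|\le 4$, and let $\psi,\widetilde\psi$ be as above. Since $(1+t)/(1+\kappa)<1-2t$, Proposition~\ref{PropositionDecay} gives
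\[ \sum_{j>q^{1-2t}}j^2|\psi(j)|^2\le1 \]
for large $q$, uniformly in $E$. In particular, $|\psi(q)|\le1$. By \eqref{CF}, the $j$-th coefficients of $J_\alpha$ and $J_{p/q}$ differ by at most $2\pi j/q^2$. As $\|\psi\|\ge1/9$, the vector $\xi=(J_\alpha-J_{p/q})\psi$ satisfies
\[ \|\xi\|\le Cq^{-1-2t}\|\psi\|=Cq^{-t}\eta\|\psi\| . \]
Now $\widetilde\psi-\psi=(J_{p/q}-z)^{-1}\xi$, so $\|\psi\|\le2\|\widetilde\psi\|$ for large $q$. Since $\delta_1$ and $\delta_q$ have the same spectral measure, we also get
\[ |\widetilde\psi(q)-\psi(q)|\le\|(J_{p/q}-\bar z)^{-1}\delta_q\|\,\|\xi\|=\|\widetilde\psi\|\,\|\xi\|\le Cq^{-t}\eta\|\widetilde\psi\|^2 . \]
Lemma~\ref{LemmaRational} then yields $\eta\|\widetilde\psi\|^2\le2\pi q+4+Cq^{-t}\eta\|\widetilde\psi\|^2$. The last term can be absorbed, and therefore
\begin{equation}\label{MassAtScale}
\mu([E-\eta,E+\eta])\le2\eta^2\|\psi\|^2\le Cq\eta=Cq^{-t}.
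\end{equation}

Let $\theta=3\Lambda(\alpha)+3$. From $q_k\ge2^{(k-1)/2}$ we get $q_{k+1}\le q_k^\theta$ for large $k$. Given a small $r>0$, choose $k$ with $q_{k+1}^{-1-t}<r\le q_k^{-1-t}$. Then $r>q_k^{-2\theta}$, so \eqref{MassAtScale} implies
\[ \mu([E-r,E+r])\le Cr^{d},\qquad d=\frac{t}{2\theta}. \]
The mass distribution principle concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemmaRational}]
Now $b_q=0$, so we work with the block of $J_{p/q}$ on $\{1,\dots,q\}$. Let $\Delta$ be its characteristic polynomial, $E_1,\dots,E_q$ its eigenvalues, which are simple, and $\phi_l$ its normalised eigenvectors. Put $r_l=1/|\Delta'(E_l)|$. Since $\prod_{j=1}^{q-1}|b_j|=q$, Cramer's rule gives $\widetilde\psi(q)=\pm q/\Delta(z)$. Taking residues, $|\phi_l(1)\phi_l(q)|=qr_l$. The symmetry $|b_{q-j}|=|b_j|$ implies $|\phi_l(1)|=|\phi_l(q)|$. Thus both spectral measures equal $q\sum_l r_l\delta_{E_l}$, and with $\eta=\im z$,
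\begin{equation}\label{Poisson}
\eta\|\widetilde\psi\|^2=q\sum_{l}\frac{r_l\,\eta}{|z-E_l|^2}.
\end{equation}

We claim that $\Delta$ has no critical value of modulus less than $4$. Consider the Hermitian matrix on a cycle of length $q$ with edge weights $\beta_j=2\sin\pi(x+jp/q)$, $0\le j<q$, where $\beta_0$ carries an additional phase $e^{\pm i\omega}$. Its characteristic polynomial is $T(z,x)-2\cos\omega\prod_j\beta_j$. Here $T$ is a sum over sets of disjoint edges, so each of its terms has at most $q/2$ factors $\beta_j^2$. Hence $T$ is a trigonometric polynomial in $x$ of degree at most $q/2$. It is invariant under $x\mapsto x+p/q$, so it does not depend on $x$, and taking $x=0$ shows that $T=\Delta$. As $|\prod_j\beta_j|=2|\sin\pi qx|$, the polynomial $\Delta-w$ has only real zeros for every $w\in[-4,4]$. This rules out critical values in $(-4,4)$. All critical values are real, so the claim follows.

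Consequently, $\Delta$ has $q$ inverse branches on $B(0,4)$, with disjoint images. By Koebe's quarter theorem, the discs $D_l=B(E_l,r_l)$ are disjoint and $|\Delta|<4$ on them. If $z\notin D_l$, then $|z-s|\le2|z-E_l|$ for $s\in D_l$, so
\[ \frac{r_l\,\eta}{|z-E_l|^2}\le2\int_{D_l\cap\mathbb R}\frac{\eta\,ds}{|z-s|^2}. \]
These terms contribute at most $2\pi q$ to \eqref{Poisson}. At most one disc $D_l$ contains $z$. For it, Schwarz's lemma gives $|\Delta(z)|\le4|z-E_l|/r_l$, so its contribution is at most $qr_l/|z-E_l|\le4q/|\Delta(z)|=4|\widetilde\psi(q)|$.
\end{proof}

\section{Growth of solutions}\label{S_Growth}

The decay of the resolvent is governed by the growth of the solutions of $H_x\psi=E\psi$. As in \cite{KKL}, we measure this growth with a Gram determinant. In this section $E$ is real.

\begin{defin}
Let $e_j(x)$ be the first row of $A_j(x)$, and let $\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $j,l\ge0$ and a finite set $F\subset\mathbb N$, define
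\[ [j,l]=e_l\,\Omega\, e_j^T,\qquad G_F=\sum_{j\in F}e_j^Te_j . \]
For real $x$, let $R_F(x)=\sqrt{\det G_F(x)}$.
\end{defin}

The sequence $l\mapsto[j,l]$ is the solution with $[j,j]=0$ and $[j,j+1]=1$, so $[j,l]$ is a trigonometric polynomial of degree at most $|l-j|$. The Cauchy--Binet formula, the identity $e_{j+m}(x)=e_j(x+m\alpha)A_m(x)$ and Minkowski's determinant inequality give, for disjoint $F$ and $F'$,
\begin{equation}\label{Gram}
R_F^2=\sum_{j,l\in F,\ j<l}[j,l]^2,\qquad R_{F+m}(x)=R_F(x+m\alpha),\qquad R_{F\cup F'}\ge R_F+R_{F'} .
\end{equation}
Since $R_{\{j,j+1\}}=1$, every interval $I$ with $|I|\ge2$ satisfies $R_I\ge|I|/3$. We improve this by a power.

\begin{thm}\label{TheoremGrowth}
Let $\Lambda(\alpha)<\infty$. There exists $\kappa\in(0,1]$, depending only on $\Lambda(\alpha)$, such that
\[ R_I(x)\ge c_\alpha|I|^{1+\kappa} \]
for all real $E$ and $x$ and all intervals $I\subset\mathbb N$ with $|I|\ge2$.
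\end{thm}

The reason is that the inequality in \eqref{Gram} is uniformly strict at the scale of each denominator.

\begin{lem}\label{LemmaStrict}
There exist absolute constants $K\ge2$ and $\varepsilon\in(0,1)$ with the following property. Let $q=q_k\ge2K$, $n=\lfloor q/K\rfloor$ and $I=\{1,\dots,n\}$, and suppose that $R_I\ge s>0$ on $\mathbb R$. Then, for some integer $m\in[q,2q)$,
\[ \max_{x\in\mathbb R} R_{I\cup(I+m)}(x)>(2+\varepsilon)s . \]
\end{lem}

If this failed, the transfer matrices would be conjugate to near rotations, and this would contradict Herman's lower bound \cite{Herman} at complex phases. A related passage to rotations appears in the renormalisation of Avila and Krikorian \cite{AvilaKrikorian}. In our setting the conjugacy may be very large, so the estimates must not depend on its size. We use Bernstein's inequalities: a vector-valued trigonometric polynomial $f$ of degree at most $D$ satisfies
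\begin{equation}\label{Bernstein}
\|f'\|_\infty\le2\pi D\|f\|_\infty,\qquad\|f(x+iy)\|\le e^{2\pi D|y|}\|f\|_\infty,
\end{equation}
where $\|\cdot\|_\infty$ is the supremum on $\mathbb R$.

\begin{proof}[Proof of Lemma~\ref{LemmaStrict}]
Assume that $R_{I\cup(I+m)}\le(2+\varepsilon)s$ on $\mathbb R$ for all $m\in[q,2q)$. We take $K$ large and then $\varepsilon$ small in terms of $K$. The constants $C$ depend on neither. Observe that $Kn\le q\le2Kn$, and that $s\le R_I\le(1+\varepsilon)s$ by \eqref{Gram}. We write $\zeta=x+iy$.

\emph{Step 1: a bounded frame.} Let $M(\zeta)$ be the $n\times2$ matrix with rows $e_1,\dots,e_n$, so that $G=G_I=M^TM$. The matrix
\[ W_m(\zeta)=M(\zeta+m\alpha)A_m(\zeta)\,\Omega\,M(\zeta)^T \]
has entries $[j,l+m]$ with $j,l\in I$. Thus it has degree at most $m+n$, and by \eqref{Gram}, $\|W_m\|_\infty\le3s$ for $m=0$ and for $m\in[q,2q)$. Also, $\det G$ has degree at most $2n$ and lies between $s^2$ and $4s^2$ on $\mathbb R$. By \eqref{Bernstein}, there is an absolute $c_0\in(0,1)$ such that
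\[ |\det G(\zeta)|\ge s^2/2\qquad\text{for }|y|\le8y_0,\quad\text{where }y_0=c_0/n. \]
In this strip, $P=MG^{-1}M^T=W_0W_0^T/\det G$ is holomorphic, with $P^2=P=P^T$ and $\|P\|\le C$. Hence $\|P'\|\le Cn$ for $|y|\le4y_0$.

We transport a frame by Kato's method \cite{Kato}. Let the columns of $Y(0)$ be a real orthonormal basis of the range of $P(0)$, and solve $Y'=(P'P-PP')Y$. The coefficient is antisymmetric, and $PY$ solves the same equation. Therefore $Y^TY=\operatorname{Id}$ and $PY=Y$, whence $YY^T=P$. On the real line $Y$ is real and has norm one, so Gr\"onwall's inequality on vertical segments gives $\|Y\|\le C$ for $|y|\le4y_0$.

We have $Y(\zeta+1)=Y(\zeta)O$ for some $O\in O(2)$. Since $M$ is periodic and $\det(Y^TM)$ does not vanish on $\mathbb R$, in fact $O=e^{\omega\Omega}$ with $|\omega|\le\pi$. Replacing $Y(\zeta)$ by $Y(\zeta)e^{-\zeta\omega\Omega}$, we make $Y$ periodic. It is still real on $\mathbb R$, bounded by $C$, and satisfies $YY^T=P$.

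\emph{Step 2: near rotations.} Let $B=Y^TM$, so that $B^TB=G$, and put
\[ \widetilde A_m(\zeta)=B(\zeta+m\alpha)A_m(\zeta)B(\zeta)^{-1}. \]
From $B\Omega B^T=(\det B)\Omega$ we get
\[ Y(\zeta+m\alpha)^TW_m(\zeta)Y(\zeta)=\det B(\zeta)\,\widetilde A_m(\zeta)\,\Omega . \]
Let $m\in[q,2q)$. As $|\det B|\ge s/2$, \eqref{Bernstein} shows that $\|\widetilde A_m\|\le e^{CK}$ for $|y|\le4y_0$.

For real $x$, let $\lambda_1,\lambda_2$ be the singular values of $\widetilde A_m(x)$. Since $G_{I+m}=B^T\widetilde A_m^T\widetilde A_mB$, we have $R_{I+m}=\lambda_1\lambda_2R_I$ and
\[ R_{I\cup(I+m)}^2=R_I^2(1+\lambda_1^2)(1+\lambda_2^2)=(R_I+R_{I+m})^2+R_I^2(\lambda_1-\lambda_2)^2 . \]
Hence $|\lambda_1\lambda_2-1|\le\varepsilon$ and $(\lambda_1-\lambda_2)^2\le5\varepsilon$. The determinant of $\widetilde A_m(x)$ is positive, so this matrix lies within $C\varepsilon^{1/2}$ of $SO(2)$. In the unitary basis that diagonalises rotations, write
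\[ \widetilde A_m=\begin{pmatrix}f_m&g_m\\ g_m^*&f_m^*\end{pmatrix},\qquad\text{where } f^*(\zeta)=\overline{f(\bar\zeta)} . \]
The functions $g_m$, $g_m^*$ and $f_mf_m^*-1$ are bounded by $C\varepsilon^{1/2}$ on $\mathbb R$. By the three lines theorem,
\begin{equation}\label{OffDiagonal}
|g_m|+|g_m^*|+|f_mf_m^*-1|\le e^{CK}\varepsilon^{1/4}\qquad\text{for }|y|\le2y_0 .
\end{equation}
For small $\varepsilon$, it follows that $\log|f_m|$ is harmonic and bounded in modulus by $CK$ in this strip. Therefore
\[ \varphi_m(x)=\log|f_m(x+iy_0)|\qquad\text{satisfies}\qquad|\varphi_m'|\le CK/y_0\le Cq . \]

The loop $x\mapsto A_m(x)$ is null-homotopic in $SL(2,\mathbb R)$, as one sees by scaling $v$ to zero. Hence $\widetilde A_m$ is null-homotopic among real matrices of positive determinant. For such matrices $|f|>|g|$, so $f_m$ has winding number zero and admits a periodic holomorphic logarithm. The mean of $\log|f_m|$ is thus the same on $y=0$ and on $y=y_0$, which gives $|\int_0^1\varphi_m|\le1$.

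\emph{Step 3: the return after $q$ steps.} Compare the upper left entries in
\[ \widetilde A_q(\zeta+m\alpha)\widetilde A_m(\zeta)=\widetilde A_m(\zeta+q\alpha)\widetilde A_q(\zeta) \]
on the line $y=y_0$. By \eqref{OffDiagonal}, the products $f_q(\zeta+m\alpha)f_m(\zeta)$ and $f_m(\zeta+q\alpha)f_q(\zeta)$ differ by at most $e^{CK}\varepsilon^{1/2}$, while both have modulus at least $e^{-CK}$. For small $\varepsilon$, this and \eqref{CF} give
\[ |\varphi_q(x+m\alpha)-\varphi_q(x)|\le1+|\varphi_m(x+q\alpha)-\varphi_m(x)|\le1+Cq\,|q\alpha-p_k|\le C . \]
The points $x+m\alpha$, $q\le m<2q$, come within $2/q$ of every point, and $|\varphi_q'|\le Cq$. So the oscillation of $\varphi_q$ is at most $C$, and hence $|\varphi_q|\le C$. Using \eqref{OffDiagonal} again, we conclude that $\|\widetilde A_q(x+iy_0)\|\le C_1$ for all $x$, with $C_1$ absolute.

Since $B$ and $B^{-1}$ are bounded on this line, $\max_x\|A_{jq}(x+iy_0)\|=O(C_1^j)$ as $j\to\infty$. But the upper left entry of $A_{jq}$ has Fourier coefficients of modulus one at the frequencies $\pm jq$, so this maximum is at least $e^{2\pi jqy_0}$. Thus $2\pi c_0K\le2\pi qy_0\le\log C_1$, which is false for large $K$.
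\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremGrowth}]
For $n\ge2$, let $\sigma(n)$ be the infimum of $R_I(x)/|I|$ over real $x$ and intervals $I$ with $|I|\ge n$. It is nondecreasing and at least $1/3$.

Let $q=q_k\ge2K$ and $n=n_k=\lfloor q_k/K\rfloor$. Lemma~\ref{LemmaStrict} with $s=n\sigma(n)$ gives a set $F=I\cup(I+m)$ such that $R_F(x_0)>(2+\varepsilon)s$ at a maximum point $x_0$. By \eqref{Gram}, $R_F$ is the norm of a vector-valued trigonometric polynomial of degree at most $3q$. By \eqref{CF}, there is an absolute $r_0$ such that $N=q_{k+r_0}\ge72\pi q/\varepsilon$. Then \eqref{Bernstein} gives
\[ R_F(x)\ge(2+\varepsilon/2)s\qquad\text{whenever }|x-x_0|\le2/N . \]
For any $x$, there is therefore $j\in[n,n+N)$ with $R_{F+j}(x)\ge(2+\varepsilon/2)s$. If $\ell\ge2N$, the complement of $F+j$ in $\{1,\dots,\ell\}$ consists of three intervals of length at least $n$. So \eqref{Gram} yields
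\[ R_{\{1,\dots,\ell\}}(x)\ge\sigma(n)\,(\ell+\varepsilon n/2). \]
Every interval of length at least $2N$ splits into intervals with lengths in $[2N,4N]$, whence $\sigma(2N)\ge(1+\varepsilon n/(8N))\sigma(n)$. Fix an absolute $r\ge r_0$ so large that $q_r\ge2K$ and $n_{k+r}\ge2q_{k+r_0}$ for all $k$. We have shown that
\begin{equation}\label{Gain}
\sigma(n_{k+r})\ge\Big(1+c\,\frac{q_k}{q_{k+r}}\Big)\sigma(n_k),\qquad k\ge r .
\end{equation}

Let $b=r(\Lambda(\alpha)+1)$. For large $j$ we have $q_{(j+1)r}\le e^{bj}$, so at least half of the ratios $q_{(l+1)r}/q_{lr}$, $1\le l\le j$, are at most $e^{2b}$. By \eqref{Gain},
\[ \sigma(n)\ge\tfrac13(1+ce^{-2b})^{j/2}\qquad\text{for }n\ge e^{bj}. \]
The theorem follows with $\kappa=\min\{1,\log(1+ce^{-2b})/(2b)\}$.
\end{proof}

We now pass to complex energies by variation of parameters, as in \cite{JitomirskayaLast,KKL}, and then change the gauge by Aubry duality.

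\begin{proof}[Proof of Proposition~\ref{PropositionDecay}]
By Theorem~\ref{TheoremGrowth}, there is $n\le C_\alpha\eta^{-1/(1+\kappa)}$ such that $\eta R_I(x)\ge1$ for all $x$ and all intervals of length $n$. Let $u=(H_x-z)^{-1}\delta_0$ and $T_j=\sum_{l>j}|u(l)|^2$ for $j\ge0$. Multiplying the equation by $\overline{u(l)}$ and summing over $l>j$ gives
\[ \im\big(\overline{u(j)}\,u(j+1)\big)=-\eta T_j . \]
Let $I$ be the shortest interval that starts at $j+1$ and has $\eta R_I\ge1$. Then $3\le|I|\le n$. By the recurrence for $e_l$, adding a site to an interval of length at least two multiplies $R$ by at most $C$. Hence $1\le\eta R_I\le C$.

Let $u_0$ be the solution at the real energy $E$ that agrees with $u$ at $j$ and $j+1$. Its real and imaginary parts have a Wronskian of modulus $\eta T_j$, so their Gram determinant in $\ell^2(I)$ is $(\eta T_jR_I)^2$. Thus $\|u_0\|_{\ell^2(I)}^2\ge2\eta R_IT_j$. On the other hand,
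\[ u(l)=u_0(l)+i\eta\sum_{j<l'<l}[l',l]\,u(l'),\qquad l>j, \]
and the kernel has Hilbert--Schmidt norm $R_I$ on $I$. Therefore
\[ \|u\|_{\ell^2(I)}^2\ge\frac{\|u_0\|_{\ell^2(I)}^2}{(1+\eta R_I)^2}\ge\frac{2\eta R_I}{(1+\eta R_I)^2}\,T_j\ge c\,T_j , \]
and so $T_{j+n}\le(1-c)T_j$. Since $T_0\le\eta^{-2}$, the phase is arbitrary and the resolvent is a symmetric matrix, we obtain
\begin{equation}\label{Green}
|\langle\delta_0,(H_x-z)^{-1}\delta_a\rangle|\le C\eta^{-1}e^{-c|a|/n},\qquad a\in\mathbb Z,\quad x\in\mathbb R .
\end{equation}

Let $\sum_{a,b}\gamma_{a,b}V^bU^a$ be the Fourier series of $(h-z)^{-1}\in\mathcal A_\alpha$. By \eqref{Landau}, $\gamma_{a,b}$ is the $b$-th Fourier coefficient in $x$ of the matrix element in \eqref{Green}. The automorphism $U\mapsto V$, $V\mapsto U^{-1}$ fixes $h$, so $|\gamma_{a,b}|=|\gamma_{-b,a}|$. Hence
\[ |\gamma_{a,b}|\le C\eta^{-1}e^{-c\max(|a|,|b|)/n}, \]
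and the series converges absolutely to $(h-z)^{-1}$. In the representation \eqref{Chiral}, $V^bU^a\delta_1$ is a unimodular multiple of $\delta_{1-a-b}$. Consequently,
\[ |\psi(j)|\le\sum_{a+b=1-j}|\gamma_{a,b}|\le Cn\,\eta^{-1}e^{-cj/n}. \qedhere \]
\end{proof}

\section{H\"older regularity}\label{S_Holder}

One may ask whether the density of states measure $d\mathcal N$, the most natural measure on $\Sigma_\alpha$, is H\"older continuous too. By the Thouless formula, this is a question about the Lyapunov exponent, and we treat it in general. For $0<\rho\le1$ and $\tau>0$, let $\mathcal C(\rho,\tau)$ be the set of $1$-periodic holomorphic maps $A$ from $\{|\im\zeta|<\rho\}$ to $SL(2,\mathbb C)$ with $\|A\|\le e^{\tau\rho}$. Define the products $A_m$ as in \eqref{Transfer}, and let
\[ L(A)=\lim_{m\to\infty}\frac1m\int_0^1\log\|A_m(x)\|\,dx,\qquad S_m=\max_{x\in\mathbb R}\log\|A_m(x)\| . \]
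By unique ergodicity, $S_m/m\to L(A)$ \cite{Furman}.

\begin{thm}\label{TheoremHolder}
Suppose that $a_1+\dots+a_k=O(k)$. There exists $\gamma=\gamma(\alpha,\tau)>0$ such that
\[ |L(A)-L(\widetilde A)|\le C_{\alpha,\tau}\|A-\widetilde A\|_\infty^\gamma\qquad\text{for all }A,\widetilde A\in\mathcal C(\rho,\tau). \]
In particular, the integrated density of states of \eqref{AMO} is H\"older continuous, and this remains true for every real analytic $1$-periodic potential $v$.
\end{thm}

Bourgain and Jitomirskaya \cite{BourgainJitomirskaya} proved that the Lyapunov exponent is continuous. H\"older estimates at Diophantine frequencies are known when it is positive, by Goldstein and Schlag \cite{GoldsteinSchlag}, and in the almost reducible regime. In particular, they hold for the almost Mathieu operator at every non-critical coupling \cite{AvilaJitomirskaya}. Neither regime contains the spectrum of \eqref{AMO}.

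The method also rules out eigenvalues at critical energies, whose absence for almost every phase was conjectured in \cite{AJM}. For the operator \eqref{AMO} itself, it is a theorem of Jitomirskaya \cite{Jitomirskaya} that there are none.

\begin{thm}\label{TheoremEigenvalues}
Let $\Lambda(\alpha)<\infty$, and let $A\in\mathcal C(\rho,\tau)$ satisfy $L(A)=0$. Then $A_m(x)w\not\to0$ for every $x\in\mathbb R$ and $w\ne0$. In particular, for every real analytic $1$-periodic $v$ and every $x$, no energy with zero Lyapunov exponent is an eigenvalue of $H_x$.
\end{thm}

Both theorems follow from a matrix version of the Denjoy--Koksma inequality, valid for every irrational $\alpha$. That in turn comes from an approximate convexity of $S_m$.

\begin{prop}\label{PropositionDK}
Let $A\in\mathcal C(\rho,\tau)$ and $F_m=S_m-mL(A)$. For all $k,n\ge0$,
\begin{equation}\label{LocalDK}
F_n\le\max_{0\le m<2q_k}F_m+C(1+\tau)\frac{n}{q_k},
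\end{equation}
and consequently
\begin{equation}\label{GlobalDK}
F_n\le C(1+\tau)\Big(a_1+\dots+a_k+\frac n{q_k}\Big).
\end{equation}
\end{prop}

\begin{lem}\label{LemmaConvexity}
Let $A\in\mathcal C(\rho,\tau)$. For all integers $1\le q\le m$,
\[ 2S_m\le\max\{2S_q,\;S_{m-q}+S_{m+q}\}+\log2+3\tau m\operatorname{dist}(q\alpha,\mathbb Z). \]
\end{lem}

The algebraic part of the lemma is a four point inequality, of the kind that underlies the avalanche principle \cite{GoldsteinSchlag,OregonReyes}.

\begin{proof}[Proof of Lemma~\ref{LemmaConvexity}]
For $X,Y,Z\in SL(2,\mathbb C)$, columns $w,w'$ and rows $\xi,\xi'$, we have
\[ (\xi YXw)(\xi'ZYw')-(\xi Yw')(\xi'ZYXw)=\det\begin{pmatrix}\xi\\ \xi'Z\end{pmatrix}\det(Xw,w'). \]
Hence $\|YX\|\|ZY\|\le\|Y\|\|ZYX\|+\|X\|\|Z\|$. Take $X=A_q(x)$, $Y=A_{m-q}(x+q\alpha)$ and $Z=A_q(x+m\alpha)$. Writing $u=\log\|A_m\|$ and $\delta=\operatorname{dist}(q\alpha,\mathbb Z)$, we get
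\[ S:=\max_{x\in\mathbb R}\big(u(x)+u(x+\delta)\big)\le\max\{2S_q,\;S_{m-q}+S_{m+q}\}+\log2 . \]
It remains to show that $S\ge2S_m-3T\delta$, where $T=\tau m$.

The function $u$ is subharmonic and $0\le u\le T\rho$. So the claim is trivial if $\delta\ge\rho$, and we assume $\delta<\rho$. By the three lines theorem,
\[ u(\zeta)\le S_m+T|\im\zeta|,\qquad u(\zeta)+u(\zeta+\delta)\le S+2T|\im\zeta| . \]
Choose a real $x_0$ with $u(x_0)=S_m$. On $B(x_0,\delta)$, the function $S_m+T\delta-u$ is nonnegative and has mean at most $T\delta$. The discs $B(x_0\pm\delta/2,\delta/2)$ are disjoint, and each fills a quarter of $B(x_0,\delta)$. So some $\zeta$ in the left one satisfies $u(\zeta)+u(\zeta+\delta)\ge2S_m-2T\delta$. As $|\im\zeta|\le\delta/2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropositionDK}]
We use a maximum principle. Put $D=50(1+\tau)$ and define the barrier
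\[ \Psi(s)=D\int_0^\infty\min(s,t)\,w(t)\,dt,\qquad w(t)=\frac{\mathbf 1_{t\ge q_k}}{t^2}+\sum_{j\ge k}\frac{\mathbf 1_{t\le4q_{j+1}}}{q_jq_{j+1}} . \]
It is increasing and concave, with $\Psi(0)=0$, $\Psi''=-Dw$ and, by \eqref{CF}, $\Psi'\le17D/q_k$. Let $\varepsilon>0$. Since $F_m=o(m)$, the sequence $F_m-\Psi(m)-\varepsilon m$ attains its maximum at some $m\ge0$. We claim that $m<2q_k$.

Otherwise, $2q_j\le m<2q_{j+1}$ for some $j\ge k$. Let $q$ be the largest multiple of $q_j$ not exceeding $m/2$. Then $q\ge m/4$ and $\operatorname{dist}(q\alpha,\mathbb Z)\le m/(2q_jq_{j+1})$. Write $\Theta=1/4+m^2/(q_jq_{j+1})$. As $L(A)\ge0$, Lemma~\ref{LemmaConvexity} gives
\begin{equation}\label{AlmostConvex}
2F_m\le\max\{2F_q,\;F_{m-q}+F_{m+q}\}+(3+2\tau)\Theta .
\end{equation}
On the other hand, $w\ge\Theta/m^2$ on $[m/2,2m]$, so the choice of $m$ implies
\begin{align*}
2F_m-F_{m-q}-F_{m+q}&\ge2\Psi(m)-\Psi(m-q)-\Psi(m+q)\ge D\Theta/16,\\
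2F_m-2F_q&\ge2\Psi(m)-2\Psi(q)\ge m\Psi'(m)\ge D\Theta .
\end{align*}
This contradicts \eqref{AlmostConvex} and proves the claim. Letting $\varepsilon\to0$ yields \eqref{LocalDK}.

By \eqref{LocalDK}, the quantity $\max_{m<2q_k}F_m$ increases by at most $C(1+\tau)a_{k+1}$ when $k$ is replaced by $k+1$. For $k=0$ it is at most $\tau$. This gives \eqref{GlobalDK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremHolder}]
Given $n\ge2$, apply \eqref{GlobalDK} with the least $k$ such that $q_k\ge n$, so that $k\le C\log n$. We obtain $D=D(\alpha,\tau)$ with $\|A_m\|_\infty\le n^De^{mL(A)}$ for all $0\le m\le n$. Let $\varepsilon=\|A-\widetilde A\|_\infty$, which we may assume small and positive. Expanding each factor of $\widetilde A_n$ as $A+(\widetilde A-A)$ gives
\[ \|\widetilde A_n\|_\infty\le n^De^{nL(A)}(1+n^D\varepsilon)^n,\qquad\text{so}\qquad L(\widetilde A)\le L(A)+n^D\varepsilon+\frac{D\log n}{n}. \]
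Choose $n=\lceil\varepsilon^{-1/(D+1)}\rceil$, and then exchange $A$ and $\widetilde A$. The estimate follows with $\gamma=1/(D+2)$.

For an analytic potential, the matrices \eqref{Transfer} with bounded complex energies lie in a single class $\mathcal C(\rho,\tau)$. The Thouless formula $L(z)=\int\log|z-s|\,d\mathcal N(s)$ then gives
\[ \frac{\log2}{2}\big(\mathcal N(E+\eta)-\mathcal N(E-\eta)\big)\le L(E+i\eta)-L(E)\le C_{\alpha,v}\,\eta^\gamma . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremEigenvalues}]
Let $\Gamma=\max_{m<2q_k}e^{S_m}$ be attained as $\|A_m(x_0)\|$. The three lines theorem and Cauchy's estimate give $\|A_m'\|_\infty\le C_{\rho,\tau}\,q_k\Gamma$. So there is $r=r(\rho,\tau)$ such that $\|A_m\|\ge\Gamma/2$ within $2/N$ of $x_0$, where $N=q_{k+r}$. Given $x$, choose $j\in[N,2N)$ with $\|A_m(x+j\alpha)\|\ge\Gamma/2$.

Since $\Lambda(\alpha)<\infty$, the ratio $N/q_k$ is bounded along a sequence $k\to\infty$. Along it, \eqref{LocalDK} shows that $X=A_j(x)$ and $Z=A_{j+m}(x)$ have norm $O(\Gamma)$. Let $w$ be a unit vector and complete it to $(w,w')\in SU(2)$. From $X^{-1}\xi=\det(\xi,Xw')\,w+\det(Xw,\xi)\,w'$ we obtain
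\[ \Gamma/2\le\|ZX^{-1}\|\le\|X\|\|Zw\|+\|Z\|\|Xw\|=O(\Gamma)\big(\|A_{j+m}(x)w\|+\|A_j(x)w\|\big). \]
As $j\to\infty$ with $k$, the sequence $A_l(x)w$ cannot tend to zero.
\end{proof}

\begin{thebibliography}{00}

\bibitem{AvilaJitomirskaya}
A. Avila, S. Jitomirskaya, Almost localization and almost reducibility. J. Eur. Math. Soc. 12 (2010) 93-131.

\bibitem{AJM}
A. Avila, S. Jitomirskaya, C.A. Marx, Spectral theory of extended Harper's model and a question by Erd\H{o}s and Szekeres. Invent. Math. 210 (2017) 283-339.

\bibitem{AvilaKrikorian}
A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles. Ann. of Math. 164 (2006) 911-940.

\bibitem{ALSZ}
A. Avila, Y. Last, M. Shamis, Q. Zhou, On the abominable properties of the almost Mathieu operator with well-approximated frequencies. Duke Math. J. 173 (2024).

\bibitem{BourgainJitomirskaya}
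J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential. J. Stat. Phys. 108 (2002) 1203-1218.

\bibitem{Chambers}
W.G. Chambers, Linear-network model for magnetic breakdown in two dimensions. Phys. Rev. 140 (1965) A135-A143.

\bibitem{Eceizabarrena}
D. Eceizabarrena, Some geometric properties of Riemann's non-differentiable function. arXiv:1907.05723 (2019).

\bibitem{Furman}
A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems. Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997) 797-815.

\bibitem{GoldsteinSchlag}
M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. Ann. of Math. 154 (2001) 155-203.

\bibitem{Harper}
P.G. Harper, Single band motion of conduction electrons in a uniform magnetic field. Proc. Phys. Soc. A 68 (1955) 874-878.

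\bibitem{HLQZ}
B. Helffer, Q. Liu, Y. Qu, Q. Zhou, Positive Hausdorff dimensional spectrum for the critical almost Mathieu operator. Comm. Math. Phys. 368 (2019) 369-382.

\bibitem{HelfferSjostrand}
B. Helffer, J. Sj\"ostrand, Semiclassical analysis for Harper's equation III. Cantor structure of the spectrum. M\'em. Soc. Math. France 39 (1989) 1-124.

\bibitem{Herman}
M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2. Comment. Math. Helv. 58 (1983) 453-502.

\bibitem{Hofstadter}
D.R. Hofstadter, Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields. Phys. Rev. B 14 (1976) 2239-2249.

\bibitem{Jitomirskaya}
S. Jitomirskaya, On point spectrum of critical almost Mathieu operators. Adv. Math. 392 (2021) 107997.

\bibitem{JK}
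S. Jitomirskaya, I. Krasovsky, Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum. arXiv:1909.04429 (2019).

\bibitem{JitomirskayaLast}
S. Jitomirskaya, Y. Last, Power-law subordinacy and singular spectra I. Half-line operators. Acta Math. 183 (1999) 171-189.

\bibitem{Kato}
T. Kato, Perturbation theory for linear operators. Springer, 1966.

\bibitem{KKL}
R. Killip, A. Kiselev, Y. Last, Dynamical upper bounds on wavepacket spreading. Amer. J. Math. 125 (2003) 1165-1198.

\bibitem{Last}
Y. Last, Zero measure spectrum for the almost Mathieu operator. Comm. Math. Phys. 164 (1994) 421-432.

\bibitem{LastShamis}
Y. Last, M. Shamis, Zero Hausdorff dimension spectrum for the almost Mathieu operator. Comm. Math. Phys. 348 (2016) 729-750.

\bibitem{LastWilkinson}
Y. Last, M. Wilkinson, A sum rule for the dispersion relations of the rational Harper's equation. J. Phys. A 25 (1992) 6123-6133.

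\bibitem{OregonReyes}
E. Oreg\'on-Reyes, The avalanche principle and negative curvature. Math. Z. 294 (2020).

\bibitem{WiegmannZabrodin}
P.B. Wiegmann, A.V. Zabrodin, Bethe-ansatz for the Bloch electron in magnetic field. Phys. Rev. Lett. 72 (1994) 1890-1893.

\bibitem{WilkinsonAustin}
M. Wilkinson, E.J. Austin, Spectral dimension and quantum dynamics for Harper's equation. Phys. Rev. B 50 (1994) 1420.

\end{thebibliography}
\end{document}
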